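\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\K}{\mathsf{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Singular Liouville systems]{Uniqueness and non-degeneracy for singular Liouville systems with log-concave weights in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Liouville systems in $\R^n$, $n\geq2$, with non-negative symmetric coupling, even log-concave weights and negative singular sources at the origin. We prove that every solution minimizes the free energy and that, up to the symmetries of the weights, it is non-degenerate and determined by its masses. No radial symmetry is assumed, and there is no bound on the masses or on the total curvature of the weights. The role of the Alexandrov--Bol inequality is played by a hidden convexity of the associated particle system.
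\end{abstract}

\maketitle

\section{Introduction}

We study the Liouville system of mean field type
\begin{equation}\label{sys}
(-\Delta)^{n/2}u_k=\sum_{l=1}^m a_{kl}\,\rho_l\,\frac{h_le^{u_l}}{\int_{\R^n}h_le^{u_l}\,dx}\quad\mbox{in }\R^n,\qquad k=1,\dots,m,
\end{equation}
where $n\geq2$, the masses $\rho_k$ are positive, and the non-zero matrix $(a_{kl})$ is symmetric and irreducible, with non-negative entries. It need not be invertible or positive definite. Problems of this form describe the mean field limit of point vortices and logarithmic gases \cite{clmp,kies} and the stationary and self-similar states of chemotactic populations \cite{wol}. For $m=1$, \eqref{sys} is the equation of prescribed Gaussian or $Q$-curvature.

\medskip

Much of what is known about uniqueness comes from two methods. The first, due to Suzuki \cite{suz} and developed in \cite{ccl,bl}, applies the Alexandrov--Bol inequality to the linearized problem. In this way Bartolucci, Jevnikar and Lin \cite{bjl} proved uniqueness and non-degeneracy for the scalar planar Dirichlet problem when $\rho\leq8\pi-2\mu_+(\Omega)$, where $\mu_+$ is the positive part of the measure $-\Delta\log h$. Coercivity depends only on the largest atom of $\mu_+$, and they asked whether uniqueness persists in the whole coercive range. This method needs no symmetry, but it is two-dimensional and it gives nothing once $\mu_+$ has mass $4\pi$. For a Gaussian weight on $\R^2$ that mass is infinite. See \cite{gjm} for a related approach to some systems of two equations.

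The second method is the reduction to radial functions. For $n=2$ and $h_k\equiv1$, Chipot, Shafrir and Wolansky \cite{csw} proved radial symmetry and found the masses for which \eqref{sys} is solvable. By an analysis of the resulting ODE system, Lin and Zhang proved uniqueness \cite{lz1} and non-degeneracy \cite{lz2} for invertible $(a_{kl})$, and treated radial solutions with a singular source \cite{lz3}. For one equation there are also arguments based on one-dimensional mass transport \cite{bcc,cc}. One of them has recently given the uniqueness of radial solutions with a power weight in higher dimension \cite{llwy}.

\medskip

Our aim is to treat systems of any size, in any dimension and with non-radial weights, without losing any part of the range of masses. The weights are the following.

\begin{df}\label{def-h}
A weight $h$ is a \emph{symmetric singular weight} if
$$h(x)=|x|^{-n\alpha}e^{-V(x)},$$
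where $\alpha\in[0,1)$ and $V:\R^n\to[0,+\infty]$ is even, convex, lower semicontinuous and finite near the origin, with $V(0)=0$.
\end{df}

For $n=2$ and finite $V$ we have $\mu_+=4\pi\alpha\delta_0+\Delta V$, whose mass is arbitrary. Both $V\equiv0$ and a hard wall around a symmetric convex set are allowed. We write $h_k=|x|^{-n\alpha_k}e^{-V_k}$ and let $\Omega_k$ be the interior of $\{V_k<\infty\}$.

\begin{df}\label{def-sol}
A \emph{solution} of \eqref{sys} is an $m$-tuple $u$ of continuous functions such that $h_ke^{u_k}\in L^1(\R^n)$ and
$$
u_k(x)=\frac1{\gamma_n}\sum_la_{kl}\rho_l\int\log\frac{1+|y|}{|x-y|}\,\mu_l(y)\,dy+\mathrm{const},\qquad \mu_l=\frac{h_le^{u_l}}{\int h_le^{u_l}},
$$
where $\gamma_n=\frac12(n-1)!\,|S^n|$. We identify solutions which differ by constants, and we also call $\mu=(\mu_1,\dots,\mu_m)$ a solution.
\end{df}

These are usually called normal solutions. They are critical points of the free energy
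$$
F(\nu)=\sum_k\rho_k\int\nu_k\log\frac{\nu_k}{h_k}+\frac1{2\gamma_n}\sum_{k,l}a_{kl}\rho_k\rho_l\iint\log|x-y|\,\nu_k(x)\nu_l(y).
$$
An $m$-tuple $\nu$ of probability densities is \emph{admissible} if, for some $q>0$ and $\Lambda<\infty$,
\begin{equation}\label{adm}
\int\big(\nu_k^q+|x|^q+V_k^2\big)\nu_k\,dx\leq\Lambda,\qquad k=1,\dots,m.
\end{equation}
Then $F(\nu)$ is finite. Solutions are admissible, see Lemma \ref{decay}. For bounded functions $\phi_k$ on $\Omega_k$ with $\int\phi_k\mu_k=0$, the second variation at $\mu$ is
$$
F''(\phi)=\sum_k\rho_k\int\phi_k^2\mu_k+\frac1{\gamma_n}\sum_{k,l}a_{kl}\rho_k\rho_l\iint\log|x-y|\,(\phi_k\mu_k)(x)(\phi_l\mu_l)(y).
$$
It vanishes on the solutions of the linearized problem
\begin{equation}\label{lin}
\phi_k(x)=\frac1{\gamma_n}\sum_la_{kl}\rho_l\int\log\frac1{|x-y|}\,(\phi_l\mu_l)(y)\,dy+\mathrm{const}\quad\mbox{in }\Omega_k.
\end{equation}
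Finally, let $\mathcal S$ be the group of homotheties $T(x)=cx+b$, $c>0$, such that each $h_k\circ T$ is a constant multiple of $h_k$. It acts on the solutions by $u\mapsto u\circ T$. We can now state the main theorem.

\begin{thm}\label{thm}
Let $h_1,\dots,h_m$ be symmetric singular weights and let $u$ be a solution of \eqref{sys}, with densities $\mu$. Then:
\begin{itemize}
\item[(i)] $F(\mu)\leq F(\nu)$ for every admissible $\nu$;
\item[(ii)] every solution with the same masses has the form $u\circ T$ with $T\in\mathcal S$;
\item[(iii)] $F''\geq0$, and if $F''(\phi)=0$, then $\phi_k=Y\cdot\n u_k+\mathrm{const}$ for all $k$, where $Y(x)=cx+b$ is a vector field whose flow lies in $\mathcal S$.
\end{itemize}
\end{thm}

We single out two cases. The first includes the self-similar profiles of multi-species Keller--Segel systems, where each $V_k$ is a positive multiple of $|x|^2$.

\begin{cor}\label{cor1}
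Suppose in addition that at least one $e^{-V_k}$ is integrable. Then, for any masses, \eqref{sys} has at most one solution. This solution is even, and $F''(\phi)>0$ for all $\phi\neq0$.
\end{cor}

The second extends the symmetry, uniqueness and non-degeneracy theorems of \cite{csw,lz1,lz2} to all dimensions, with a different negative source for each component.

\begin{cor}\label{cor2}
Let $h_k=|x|^{-n\alpha_k}$ with $\alpha_k\in[0,1)$. If some $\alpha_k>0$, then every solution is radial, the masses determine it up to dilations, and the bounded solutions of \eqref{lin} come from dilations. If all $\alpha_k=0$, the same holds up to translations.
\end{cor}

\begin{rem}
The sign conditions cannot be dropped. In the plane there are larger families of solutions for the weight $|x|^2$, see \cite{pt}, and for the $SU(3)$ Toda system, where $a_{12}<0$, see \cite{jw}. We do not discuss existence. We also stress that Theorem \ref{thm} concerns the logarithmic kernel of the whole space. It does not answer the question of \cite{bjl}, which is about the Dirichlet problem with several sources.
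\end{rem}

Our proof depends on the evenness of the weights, which leaves the following question.

\medskip

\textbf{Open problem.} Let $m=1$ and $h=e^{-V}$, with $V$ convex but not even. Is the solution of \eqref{sys} unique up to $\mathcal S$?

\medskip

We now describe the proof. As in \cite{clmp,kies}, $F$ is the limit free energy of a system of about $N$ particles. Each factor $|x_i-x_j|^{-2\theta}$ of the Gibbs density is a mixture of Gaussians $\exp(-\frac12e^{s_{ij}}|x_i-x_j|^2)$. The resulting measure in the variables $(x,s)$ is not log-concave. However, it is log-concave in $x$ for fixed $s$, and its marginal in $s$ is log-concave by the inequality behind the (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{cfm}. That theorem was applied to Gaussian mixtures in \cite{ent}.

Any solution of \eqref{sys}, stable or not, gives an almost critical point of the entropy at both levels, and we use transport inequalities in the style of \cite{ov,ce} to turn it into an almost minimizer. This part was inspired by the uniqueness of Gibbs states for convex interactions \cite{fs}. The main obstacle is that the transport distance in the variables $s$ is far too large. We reduce it by conditioning on a sparse random graph, at an entropy cost $O(N/\log N)$. The remainder in the convexity inequality then controls the directions in which each particle sees the others, and these determine a solution up to a homothety.

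\medskip

Section \ref{sec-conv} contains the convexity inequalities. In Section \ref{sec-est} we apply them to the particle system, and in Section \ref{sec-proof} we deduce Theorem \ref{thm} and its corollaries.

\section{Convexity analysis for Gaussian mixtures}\label{sec-conv}

In this section we first recall a transport inequality and then prove a form of the (B)-theorem with a remainder. We denote the relative entropy by $H(\cdot|\cdot)$, and for a convex function $W$ we set
$$B_W(y,x)=W(y)-W(x)-\n W(x)\cdot(y-x)\geq0.$$
The next inequality is due to Cordero-Erausquin \cite{ce}. We include the proof because our densities are singular.

\begin{lem}\label{tangent}
Let $W:\R^d\to(-\infty,+\infty]$ be convex and finite near $0$, and let $D$ be the interior of $\{W<\infty\}$. Let $P=fe^{-W}dx$ and $Q=ge^{-W}dx$ be probability measures with finite second moments, and let $T$ be the optimal map from $P$ to $Q$ for the quadratic cost. Suppose that $f\in W^{1,1}_{\rm loc}(D)$ is positive a.e., that $\log f$ and $\n\log f\cdot(T-x)$ are in $L^1(P)$, and that $(\log g)_+\in L^1(Q)$. Then
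$$
\int\log g\,dQ\geq\int\Big(\log f+\n\log f\cdot(T-x)+B_W(T,x)\Big)\,dP.
$$
\end{lem}

\begin{proof}
We have $T=\n\varphi$ with $\varphi$ convex and finite on $D$, so $T$ is locally bounded in $D$. By \cite{mc}, the equation $fe^{-W}=g(T)e^{-W(T)}\det D^2\varphi$ holds a.e., with the Alexandrov Hessian. Hence
$$\log g(T)\geq\log f+W(T)-W-(\Delta\varphi-d).$$
We multiply by $\chi fe^{-W}$, where $0\leq\chi\leq1$ is Lipschitz with compact support in $D$. The Alexandrov Laplacian is at most the distributional one, so an integration by parts gives
$$
\int\chi\log g(T)\,dP\geq\int\chi\Big(\log f+\n\log f\cdot(T-x)+B_W(T,x)\Big)dP+\int\n\chi\cdot(T-x)\,dP.
$$
Take $\chi(x)=\psi\big(j(1-\|x\|)\big)\psi(j/|x|)$, where $\|\cdot\|$ is the gauge of $D$ and $\psi(t)=\min\{1,(t-1)_+\}$. By convexity $\n\|x\|\cdot(T-x)\leq1-\|x\|$, and therefore
$$\n\chi\cdot(T-x)\geq-2\cdot\mathbf 1_{\{1-\|x\|\leq2/j\}}-4|T-x|/j.$$
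We let $j\to\infty$ and use Fatou's lemma.
\end{proof}

We shall use two known facts about a probability measure $\Gamma$ on a Euclidean space with density proportional to $e^{-|z|^2/2-W(z)}$, where $W$ is even and convex.
\begin{itemize}
\item[(BL)] For $r\geq1$, the $r$-th absolute moment under $\Gamma$ of a linear functional of norm at most one does not exceed that of a standard Gaussian variable \cite[Theorem 5.1]{brl}.
\item[(CFM)] $\Var_\Gamma\psi\leq\frac12\int|\n\psi|^2\,d\Gamma$ for every even $\psi\in C^1$ whose gradient has polynomial growth \cite{cfm}.
\end{itemize}
By monotone approximation, $W$ may be non-smooth and may take the value $+\infty$.

Let $\mathcal E$ be a finite set and, for $e\in\mathcal E$, let $x\mapsto x_e$ be a linear map from $\R^d$ to $\R^n$. Let $\e>0$ and let $U$ be even, convex and finite near $0\in\R^d$. For $s\in\R^{\mathcal E}$ we define a linear map $J_s$ and a probability measure $\sigma_s$ by
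\begin{equation}\label{J}
J_sx=\Big(\big(\mathrm e^{s_e/2}x_e\big)_{e\in\mathcal E},\ \sqrt\e\,x\Big),\qquad \sigma_s=\exp\Big(\Phi(s)-\tfrac12|J_sx|^2-U(x)\Big)dx,
\end{equation}
where $\Phi(s)$ is the normalizing constant. The components of $g=J_sx$ indexed by $\mathcal E$ are denoted by $g_e$. The image $\Gamma_s$ of $\sigma_s$ under $J_s$ is of the above type on the range of $J_s$. Thus (BL) gives
\begin{equation}\label{second}
\int|g_e|^2\,d\Gamma_s\leq n.
\end{equation}
Moreover, Lemma \ref{tangent} with $P=\sigma_s$ and $f=1$ gives Talagrand's inequality: the optimal map $T$ from $\sigma_s$ to a probability measure $Q$ with finite second moment satisfies
\begin{equation}\label{tal}
\int|J_sT(x)-J_sx|^2\,d\sigma_s\leq2H(Q|\sigma_s).
\end{equation}

\begin{pro}\label{B}
The function $\Phi$ is convex. If $\Psi\in C^1$ and $|\n\Psi|\leq1$, then for all $s,s'$ and all $\tau\in(0,1)$,
$$
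\Big|\int\Psi\,d\Gamma_{s'}-\int\Psi\,d\Gamma_s\Big|\leq\Big(B_\Phi(s',s)\log\frac1\tau\Big)^{1/2}+\tau\sqrt n\,|s'-s|.
$$
\end{pro}

\begin{proof}
The measures $\Gamma_s$ are even, so we may replace $\Psi$ by its even part. Let $a=s'-s$, $\Gamma^\lambda=\Gamma_{s+\lambda a}$, $\varphi(\lambda)=\Phi(s+\lambda a)$ and $\psi_0(g)=\frac12\sum_ea_e|g_e|^2$. Consider the bilinear form
$$
\mathfrak b(\psi_1,\psi_2)=\frac12\int\n\psi_1\cdot\n\psi_2\,d\Gamma^\lambda-\Cov_{\Gamma^\lambda}(\psi_1,\psi_2).
$$
The gradients are taken in the ambient space, so they dominate the gradients along the range of $J_{s+\lambda a}$. By (CFM), $\mathfrak b$ is non-negative on even functions.

For fixed $x$, the point $g=J_{s+\lambda a}x$ satisfies $\partial_\lambda g=\frac12\n\psi_0(g)$ and $\partial_\lambda\frac12|g|^2=\psi_0(g)$. It follows that
$$\varphi'=\int\psi_0\,d\Gamma^\lambda,\qquad\frac d{d\lambda}\int\psi\,d\Gamma^\lambda=\mathfrak b(\psi,\psi_0).$$
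Hence $\varphi''=\mathfrak b(\psi_0,\psi_0)\geq0$, and $\varphi''\leq n|a|^2$ by \eqref{second}. Since $\mathfrak b(\Psi,\Psi)\leq1$, the Cauchy--Schwarz inequality for $\mathfrak b$ gives $|\frac d{d\lambda}\int\Psi\,d\Gamma^\lambda|\leq\sqrt{\varphi''}$. We integrate separately over $[0,1-\tau]$ and $[1-\tau,1]$. On the first interval we use Cauchy--Schwarz and the identity $B_\Phi(s',s)=\int_0^1(1-\lambda)\varphi''\,d\lambda$.
\end{proof}

\section{Free energy estimates for Liouville systems}\label{sec-est}

In this section we compare a solution with an arbitrary admissible competitor. We begin with some standard bounds. Let $w_k(x)=\min\{1,|x|\}^{\alpha_k}$.

\begin{lem}\label{decay}
Every solution $\mu$ is admissible, and each $u_k$ is bounded above. Moreover, there is $p\in(1,2)$ such that, for all $k$ and all $y\in\R^n$,
\begin{equation}\label{kernel}
\int|x|^{p-1}\mu_k\,dx<\infty,\qquad\int\frac{w_k(x)^p}{|x-y|^p}\,\mu_k(x)\,dx\leq\frac C{(1+|y|)^p}.
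\end{equation}
\end{lem}

\begin{proof}
Let $E_k$ be the largest subspace on which $V_k$ vanishes, let $d_k$ be its dimension, and let $x'$ be the projection of $x$ on $E_k^\perp$. By convexity and evenness, $V_k(x)=V_k(x')\geq c|x'|-C$. Let $m_k=\gamma_n^{-1}\sum_la_{kl}\rho_l\mu_l$ and $\beta_k=\int m_k>0$. From $|x-y|\leq(1+|x|)(1+|y|)$ we get $u_k\geq-\beta_k\log(1+|x|)-C$. Since $h_ke^{u_k}$ is integrable on a tube around $E_k$, it follows that $\beta_k+n\alpha_k>d_k$.

Next, $1+|y|\leq(2+|x|)\max\{1,|x-y|\}$. Splitting the integral at a large fixed value of $|y|$ we obtain, for each small $\eta>0$ and all large $|x|$,
$$
u_k(x)\leq-(\beta_k-\eta)\log|x|+v_k(x),\qquad v_k(x)=\int\log_+\frac1{|x-y|}\,m_k(y)\,dy.
$$
The mass of $m_k$ in $B_2(x)$ tends to zero as $|x|\to\infty$. So, as in \cite{bm}, Jensen's inequality gives $\int_{B_1(x)}e^{2v_k}\leq C$ for large $|x|$. Then every $\mu_l$ is bounded in $L^2(B_1(x))$, and therefore $v_k$ is bounded at infinity. Thus $u_k$ is bounded above and, for some $\delta\in(0,1)$,
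$$
\mu_k\leq C|x|^{-n\alpha_k}\ \mbox{ for }|x|\leq3,\qquad\mu_k\leq C|x|^{-d_k-2\delta}e^{-V_k}\ \mbox{ for }|x|\geq1.
$$
These bounds give \eqref{adm} and the first part of \eqref{kernel}, with $p=1+\delta$.

For $|y|\leq2$ the second part follows from H\"older's inequality, because $(n-p)\alpha_k+p<n$. For $|y|>2$ only the ball $|x-y|<|y|/2$ needs attention. Its contribution is exponentially small if $d_k=0$. If $d_k\geq1$, it is at most
$$
C|y|^{-d_k-2\delta}\int_{\{z\in E_k:\,|z|\leq|y|\}}(1+|z|)^{-p}\,dz\leq C|y|^{-1-2\delta}.\qedhere
$$
\end{proof}

We extend functions $\omega$ on $S^{n-1}$ to $\R^n\setminus\{0\}$ by $\omega(z)=\omega(z/|z|)$, and we write $k\sim l$ if $a_{kl}>0$. For $k\sim l$ we set
$$L^{kl}_\omega(\nu)=\int\exp(-\omega*\nu_l)\,\nu_k\,dx.$$
The main estimate of the paper is the following.

\begin{pro}\label{key}
Let $\mu$ be a solution, let $\nu$ satisfy \eqref{adm}, and set $\mathcal D=F(\nu)-F(\mu)$. Then $\mathcal D\geq0$. Moreover, if $k\sim l$ and $\omega\in C^\infty(S^{n-1})$ is positive, then
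\begin{equation}\label{key-est}
\big|L^{kl}_\omega(\nu)-L^{kl}_\omega(\mu)\big|^2\leq C\Big(\mathcal D+\frac1{\log N}\Big)\log\log N\qquad\mbox{for all }N\geq N_0,
\end{equation}
where $C$ and $N_0$ depend on $\nu$ only through $q$ and $\Lambda$.
\end{pro}

\begin{proof}
Throughout, $N$ is large and the constants $C,c>0$ have the stated dependence. They may change from line to line.

\medskip

\textbf{Step 1. The particle system.}
Take $p$ from Lemma \ref{decay} and define $\e$ by $\e^{p/2}=N^{1/p-1}$. Note that $\e\geq N^{-1/2}$. For an admissible density $\nu_k$ let
$$\nu_k^\e=z(\nu_k)^{-1}e^{-\e|x|^2/2}\nu_k,\qquad z(\nu_k)=\int e^{-\e|x|^2/2}\nu_k\,dx.$$
By \eqref{adm} we have $1-z(\nu_k)\leq CN^{-c}$ and
\begin{equation}\label{eps}
\nu_k^\e\leq2\nu_k,\qquad\|\nu_k^\e/\nu_k-1\|_{L^2(\nu_k)}\leq CN^{-c},\qquad\int|x|^r\nu_k^\e\leq C_r\e^{-r/2}.
\end{equation}
Condition \eqref{adm} also bounds $\log(\nu_k/h_k)$ in $L^2(\nu_k)$, and it bounds all the moments of $\log|x|$ and $\log|x-y|$ under $\nu_k\otimes\nu_l$. The same statements hold for $\mu$.

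Take disjoint index sets $I_k$ with $|I_k|=\lfloor N\rho_kz(\mu_k)\rfloor$, and let $x=(x_i)$ consist of one point of $\R^n$ for each index. The set $\mathcal E$ contains edges of two kinds:
\begin{itemize}
\item an \emph{inner} edge for each unordered pair of distinct indices $i\in I_k$, $j\in I_l$ with $k\sim l$; we set $x_e=x_i-x_j$, in either order, and $\theta_e=a_{kl}/(2\gamma_nN)$;
\item a \emph{root} edge for each $i\in I_k$ with $\alpha_k>0$; we set $x_e=x_i$ and $\theta_e=n\alpha_k/2$.
\end{itemize}
Thus $\sum_e\theta_e\leq CN$. We use the notation \eqref{J} with $U(x)=\sum_k\sum_{i\in I_k}V_k(x_i)$. The Gibbs measure is
$$M(dx)=\exp\Big(-U(x)-\frac\e2|x|^2\Big)\prod_e|x_e|^{-2\theta_e}\,dx.$$
We do not need it to be finite.

Given $x$, we draw a pair $(s,G)$ as follows. Let $t_e=\mathrm e^{s_e}=2\zeta_e/|x_e|^2$, where the $\zeta_e$ are independent Gamma variables of shape $\theta_e$ and scale one. Then put each inner edge in the set $G$ independently, with probability $1-\exp(-N^2t_e/2)$. We denote this law by $\K(\cdot|x)$, and we use the same letter for its marginals and conditional laws. Given $x$, the variable $s_e$ has density
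$$\frac1{\Gamma(\theta_e)}\Big(\frac{t_e|x_e|^2}2\Big)^{\theta_e}\exp\Big(-\frac{t_e|x_e|^2}2\Big).$$
Hence the joint measure $\mathbf M=M\otimes\K$ factorizes as
\begin{equation}\label{fact}
\mathbf M(dx,ds,G)=\sigma_s(dx)\,e^{-\Phi(s)-W_G(s)}\,ds,
\end{equation}
where
$$
W_G(s)=\mathrm{const}-\sum_e\theta_es_e+\sum_{e\notin G,\ e\ \rm inner}\frac{N^2t_e}2-\sum_{e\in G}\log\big(1-\exp(-N^2t_e/2)\big).
$$
The function $W_G$ is convex, because $t/(\mathrm e^t-1)$ is decreasing.

We compare two probability laws.
\begin{itemize}
\item Under $P$, the points $x_i$ are independent with law $\mu_k^\e$ for $i\in I_k$, and $(s,G)$ has law $\K(\cdot|x)$.
\item Under $Q$, the set $G$ has the same law $P_G$ as under $P$. The points, now called $y_i$, are independent of each other and of $G$, with laws $\nu_k^\e$. Finally $s$ has law $\K(\cdot|y,G)$.
\end{itemize}
Let $f$ and $f_\nu$ be the densities with respect to $M$ of the laws of $x$ and $y$. Then
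$$\frac{dP}{d\mathbf M}=f(x),\qquad\frac{dQ}{d\mathbf M}=f_\nu(y)\frac{P_G(G)}{\K(G|y)}.$$
By \eqref{eps} and the Cauchy--Schwarz inequality,
\begin{equation}\label{free}
\E_P\log f=NF(\mu)+O(N^{1-c}),\qquad\E_Q\log f_\nu=NF(\nu)+O(N^{1-c}).
\end{equation}

\medskip

\textbf{Step 2. The effect of the random graph.}
We claim that
\begin{equation}\label{graph}
\E_y\,H\big(P_G\,|\,\K(\cdot|y)\big)\leq\frac{CN}{\log N},
\end{equation}
where the entropy is between laws of $G$. Take $x$ and $y$ independent. For an inner edge put $r=|x_e|$, $r'=|y_e|$ and
$$\kappa=\log(1+N^2/r^2),\qquad\kappa'=\log(1+N^2/r'^2).$$
Given $x$, the events $e\notin G$ are independent with probabilities $\exp(-\theta_e\kappa)$. This is the probability that a Poisson variable of mean $\theta_e\kappa$ vanishes. Relative entropy is convex and decreases under maps, so the left side of \eqref{graph} is at most
$$
\E\sum_{e\ \rm inner}\theta_e\Big(\kappa\log\frac\kappa{\kappa'}-\kappa+\kappa'\Big)\leq\E\sum_{e\ \rm inner}\theta_e\frac{(\kappa-\kappa')^2}{\kappa'}.
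$$
We have $|\kappa-\kappa'|\leq2|\log(r/r')|$. Distinguishing the cases $r'^2\leq N$ and $r'^2>N$, we also find $1/\kappa'\leq1/\log N+2r'^2/N$. Since $\E r'^4\leq C\e^{-2}\leq CN$, the claim follows.

Next, let $(s,G)$ be distributed as under $P$, and let $s'$ be the image of $s$ under the optimal map from $P(ds|G)$ to $Q(ds|G)$. Thus $(s',G)$ is distributed as under $Q$. We claim that
\begin{equation}\label{dist}
\E|s'-s|^2\leq CN\log^3N.
\end{equation}
By optimality it suffices to find one coupling with this bound. Take $(x,G)$ as under $P$ and $y$ independent of it, and couple $\K(\cdot|x,G)$ with $\K(\cdot|y,G)$ edge by edge.

For a root edge we use the same $\zeta_e$. Then $|s_e-s_e'|=2|\log(|x_e|/|y_e|)|$, and these edges contribute at most $CN$.

For an inner edge $e\notin G$, the conditional law of $t_e$ is that of $2\zeta_e/(N^2+r^2)$. Using the same $\zeta_e$ we get $|s_e-s_e'|\leq(r^2+r'^2)/N^2$, and these edges contribute at most $C$.

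For $e\in G$, the conditional density of $s_e$ is proportional to
$$\int_{r^2}^{r^2+N^2}t_e^{1+\theta_e}\exp(-t_ev/2)\,dv.$$
So $t_e$ has the law of $2\zeta/v$, where $\zeta$ is a Gamma variable of shape $1+\theta_e$ and $v\in[r^2,r^2+N^2]$ is random. Hence the conditional mean of $s_e^2+s_e'^2$ is at most $C(\log^2N+\log^2r+\log^2r')$. Given $x$, the probability that $e\in G$ is at most $\theta_e\kappa\leq C(\log N+|\log r|)/N$. Summing over $e$ we obtain \eqref{dist}. These descriptions also show that $P(ds|G)$ and $Q(ds|G)$ have finite second moments.

\medskip

\textbf{Step 3. Convexity in $x$.}
By \eqref{fact}, under $P$ the law of $x$ given $(s,G)$ is
$$P_s=\frac f{\bar f(s)}\,\sigma_s,\qquad\bar f(s)=\int f\,d\sigma_s.$$
We claim that
\begin{equation}\label{xstep}
\E_PH(P_s|\sigma_s)\leq CN^{1-c}.
\end{equation}
This is where the equation enters. We have
$$\log f=\sum_k\sum_{i\in I_k}u_k(x_i)+\sum_{e\ \rm inner}2\theta_e\log|x_e|+\mathrm{const}.$$
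In particular $f\in W^{1,1}_{\rm loc}$ and $f$ has polynomial growth. Let $Z(z)=z/|z|^2$. By Definition \ref{def-sol}, $\gamma_n\n u_k=-\sum_la_{kl}\rho_l\,Z*\mu_l$. So for $i\in I_k$ we can write $\gamma_n\n_i\log f=\sum_la_{kl}(A_l+A_l')$, with
\begin{align*}
A_l&=\frac1N\sum_{j\in I_l\setminus\{i\}}\big(Z(x_i-x_j)-Z*\mu_l^\e(x_i)\big),\\
A_l'&=Z*\Big(\frac{|I_l\setminus\{i\}|}N\,\mu_l^\e-\rho_l\mu_l\Big)(x_i).
\end{align*}
Given $x_i$, the terms of $A_l$ are independent and centred. For real variables of this kind, $\E|\sum X_j|^p\leq2\sum\E|X_j|^p$, see \cite{vbe}. With \eqref{kernel} this gives $\|w_k(x_i)A_l\|_{L^p(P)}\leq CN^{1/p-1}$. By the choice of $|I_l|$, the density in $A_l'$ is bounded in absolute value by $C\big(N^{-1}+(\sqrt\e\,|y|)^p\big)\mu_l(y)$. Minkowski's inequality and \eqref{kernel} then give $\|w_k(x_i)A_l'\|_{L^p(P)}\leq C(N^{-1}+\e^{p/2})$. Hence
\begin{equation}\label{force}
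\|w_k(x_i)\,\n_i\log f\|_{L^p(P)}\leq C\e^{p/2}.
\end{equation}

Let $t_i$ be the value of $t_e$ on the root edge at $i$, or $0$ if there is none, and let $\lambda_i=(\e+t_i)^{-1/2}$. Since $|x_i|\leq\lambda_i|J_sx|$, (BL) gives $\|x_i\|_{L^{p'}(\sigma_s)}\leq C\lambda_i$, where $p'=p/(p-1)$. We apply Lemma \ref{tangent} to the transport from $P_s$ to $\sigma_s$. With H\"older's inequality, it gives
\begin{equation}\label{hwi}
H(P_s|\sigma_s)\leq\sum_i\Big(\int|x_i|\,|\n_i\log f|\,dP_s+C\lambda_i\|\n_i\log f\|_{L^p(P_s)}\Big)
\end{equation}
for a.e. $s$ such that the right side is finite.

It remains to take expectations. We have $|x_i|\leq w_k(x_i)(1+|x_i|)$ and $\|1+|x_i|\|_{L^{p'}(P)}\leq C\e^{-1/2}$. Moreover,
$$\E_P[\lambda_i^p\,|\,x]\leq C\e^{-p/2}w_k(x_i)^p.$$
This is clear if $\alpha_k=0$ or $|x_i|\geq1$. Otherwise it follows from $\e+t_i\geq\e\,t_i^{\alpha_k}$, because a Gamma variable of shape $n\alpha_k/2$ has a finite moment of order $-p\alpha_k/2$. By \eqref{force}, the right side of \eqref{hwi} has expectation at most $CN\e^{(p-1)/2}$. This proves \eqref{xstep}.

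\medskip

\textbf{Step 4. Convexity in $s$.}
The function $\bar f$ is smooth and positive. Let $b_e$ and $\tilde b_e$ be the norms of $g_e=\sqrt{t_e}\,x_e$ in $L^2(P_s)$ and in $L^2(\sigma_s)$. Then $\partial_e\log\bar f=\frac12(\tilde b_e^2-b_e^2)$. By \eqref{second} and \eqref{tal},
$$\tilde b_e\leq\sqrt n,\qquad\sum_e(b_e-\tilde b_e)^2\leq2H(P_s|\sigma_s).$$
For $A\geq n$, we separate the edges with $b_e^2\leq A$ from the others and obtain
$$|\n\log\bar f|^2\leq2A\,H(P_s|\sigma_s)+A^{-1}\sum_eb_e^6.$$
Under $P$ we have $|g_e|^2=2\zeta_e$, so $\E_P\sum_eb_e^6\leq8\sum_e\E\zeta_e^3\leq CN$. Taking for $A$ a small power of $N$ and using \eqref{xstep}, we find
\begin{equation}\label{slope}
\E_P|\n\log\bar f|^2\leq CN^{1-c}.
\end{equation}

With respect to $e^{-\Phi-W_G}ds$, the pair $(s,G)$ has density $\bar f$ under $P$. Let $\bar g$ be its density under $Q$, and let $Q_{s,G}$ be the law of $y$ given $(s,G)$. By \eqref{fact} and the chain rule for the entropy, together with \eqref{free}, \eqref{graph} and \eqref{xstep},
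\begin{align*}
\E_P\log\bar f&=\E_P\log f-\E_PH(P_s|\sigma_s)\geq NF(\mu)-CN^{1-c},\\
\E_Q\log\bar g&\leq NF(\nu)+\frac{CN}{\log N}-\E_QH(Q_{s,G}|\sigma_s).
\end{align*}
The same decomposition shows that $\log\bar f\in L^1(P)$ and $(\log\bar g)_+\in L^1(Q)$.

For each $G$ we apply Lemma \ref{tangent} to $P(ds|G)$ and $Q(ds|G)$, with the function $\Phi+W_G$, which is convex by Proposition \ref{B}. We then average over $G$. Since $G$ has the same law under $P$ and $Q$, the normalizing constants cancel and we obtain
$$
\E_Q\log\bar g\geq\E_P\log\bar f+\E\big[\n\log\bar f(s)\cdot(s'-s)\big]+\E B_\Phi(s',s).
$$
By \eqref{dist} and \eqref{slope}, the middle term is $O(N^{1-c})$. Therefore
\begin{equation}\label{main}
\E B_\Phi(s',s)+\E_QH(Q_{s,G}|\sigma_s)\leq N\mathcal D+\frac{CN}{\log N}.
\end{equation}
The left side is non-negative. Letting $N\to\infty$ we conclude that $\mathcal D\geq0$.

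\medskip

\textbf{Step 5. Proof of \eqref{key-est}.}
Choose disjoint sets $I\subset I_k$ and $I'\subset I_l$, each with at least $cN$ elements. We orient the edges between them so that $x_e=x_i-x_j$ for $i\in I$ and $j\in I'$, and we call $\theta$ their common parameter. The number $\theta|I'|$ lies between two positive constants. Define
$$
\chi(z)=\frac{|z|^2}2\Big(\exp\frac{\omega(z)}{\theta|I'|}-1\Big),\qquad\Psi(g)=\sum_{i\in I}\exp\Big(-\sum_{j\in I'}\chi(g_{ij})\Big).
$$
Since $\omega>0$, we have $\chi\in C^1$ and $|\n\chi|^2\leq C\chi$. The terms of $\Psi$ depend on disjoint sets of variables, so $|\n\Psi|^2\leq CN$.

We pass from $P_s$ to $\sigma_s$ by \eqref{tal}, from $\Gamma_s$ to $\Gamma_{s'}$ by Proposition \ref{B} with $\tau=(\log N)^{-2}$, and from $\sigma_{s'}$ to $Q_{s',G}$ by \eqref{tal} again. In view of \eqref{dist}, \eqref{xstep} and \eqref{main}, this yields
\begin{equation}\label{obs}
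\big|\E_P\Psi(J_sx)-\E_Q\Psi(J_sy)\big|^2\leq CN^2\Big(\mathcal D+\frac1{\log N}\Big)\log\log N.
\end{equation}

We now compute the two expectations. Under $\K(\cdot|x)$ we have $g_e=\sqrt{2\zeta_e}\,x_e/|x_e|$. The Laplace transform of the Gamma law shows that the mean of $\Psi(J_sx)$ under $\K(\cdot|x)$ is
$$\bar\Psi(x)=\sum_{i\in I}\exp\Big(-\frac1{|I'|}\sum_{j\in I'}\omega(x_i-x_j)\Big).$$
Given $x_i$, the inner average has variance $O(1/N)$. With \eqref{eps} it follows that
$$
\E_P\bar\Psi(x)=|I|L_\omega^{kl}(\mu)+O(N^{1-c}),\qquad\E_Q\bar\Psi(y)=|I|L_\omega^{kl}(\nu)+O(N^{1-c}).
$$
By the definition of $P$, $\E_P\Psi(J_sx)=\E_P\bar\Psi(x)$. Under $\K(\cdot|y)$, the variable $\Psi(J_sy)$ is a sum of $|I|$ independent terms with values in $[0,1]$. The entropy of $Q(\cdot|y)$ relative to $\K(\cdot|y)$ is the one in \eqref{graph}. So Hoeffding's lemma and the variational formula for the entropy give
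$$\big|\E_Q\Psi(J_sy)-\E_Q\bar\Psi(y)\big|^2\leq\frac{|I|}2\cdot\frac{CN}{\log N}.$$
Inserting these relations in \eqref{obs} we obtain \eqref{key-est}.
\end{proof}

\section{The proof of Theorem \ref{thm}}\label{sec-proof}

In this section we show that the quantities $L_\omega^{kl}$ determine a solution up to a homothety, both globally and to first order. For a probability density $\nu$ on $\R^n$ we consider the spatial distribution function, see \cite{kol},
$$R^\nu(x)=\int\frac{x-z}{|x-z|}\,\nu(z)\,dz.$$
It is the gradient of $\int(|x-z|-|z|)\nu(z)\,dz$. This function is $C^1$, asymptotic to $|x|$, and strictly convex because $n\geq2$. Hence $R^\nu$ is a homeomorphism of $\R^n$ onto the open unit ball. For a homothety $T$ we have $R^{T_\#\nu}\circ T=R^\nu$, where $T_\#$ denotes the push-forward. On an open set where $\nu$ is locally bounded, $\omega*\nu$ is $C^1$ for every smooth $\omega$, and $DR^\nu$ is positive definite.

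Fix $r_0>0$ such that $B_{r_0}(0)\subset\Omega_k$ for all $k$.

\begin{lem}\label{geom}
Let $X$ be a continuous vector field on a connected open set $D\subset\R^n$. Suppose that, for a.e. $\xi\in S^{n-1}$, the function $X\cdot\xi$ agrees a.e. on $D\cap\{|x\cdot\xi|<r_0\}$ with a function of $x\cdot\xi$. Then $X(x)=cx+b$ for some $c\in\R$ and $b\in\R^n$.
\end{lem}

\begin{proof}
A small ball in $D$ lies in $\{|x\cdot\xi|<r_0\}$ for a non-empty open set of $\xi$. On such a ball we may assume, by mollification, that $X$ is smooth. Almost all of these $\xi$ are eigenvectors of the transpose of $DX(x)$, so $DX(x)=c(x)\mathrm{Id}$. Since $n\geq2$, the function $c$ is constant on the ball. We conclude by connectedness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Statement (i) is contained in Proposition \ref{key}.

\medskip

\textbf{Proof of (ii).} Let $v$ be another solution, with densities $\nu$. Applying (i) to both solutions we get $F(\mu)=F(\nu)$. Letting $N\to\infty$ in \eqref{key-est}, we find that $L_\omega^{kl}(\mu)=L_\omega^{kl}(\nu)$ for $k\sim l$ and all smooth $\omega>0$. Take $\omega=1+\sum_jt_j\omega_j$, with finitely many smooth $\omega_j$ and small $t_j$. By the uniqueness of the Laplace transform, the law of $(\omega_j*\mu_l)_j$ under $\mu_k$ equals the law of $(\omega_j*\nu_l)_j$ under $\nu_k$.

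Let $S_l=(R^{\nu_l})^{-1}\circ R^{\mu_l}$. Taking for $\omega_1,\dots,\omega_n$ the coordinate functions, we obtain $(S_l)_\#\mu_k=\nu_k$. If we add one more function $\omega$, both laws are carried by graphs of continuous functions of the first $n$ variables. Hence $\omega*\mu_l=(\omega*\nu_l)\circ S_l$ on $\Omega_k$. By dominated convergence this extends to indicator functions of hemispheres, that is,
$$
\mu_l\big(\{z\cdot\xi<x\cdot\xi\}\big)=\nu_l\big(\{z\cdot\xi<S_l(x)\cdot\xi\}\big),\qquad x\in\Omega_k,\ \xi\in S^{n-1}.
$$
If $|x\cdot\xi|<r_0$, the left side lies in $(0,1)$. In this range the distribution function of $z\cdot\xi$ under $\nu_l$ is invertible, because $\nu_l$ is positive on the convex set $\Omega_l$ which carries it. Thus $S_l(x)\cdot\xi$ is an increasing function of $x\cdot\xi$. By Lemma \ref{geom}, $S_l$ agrees on $\Omega_k$ with a homothety $T$.

It follows that $\nu_k=T_\#\mu_k$, and so $S_k=T$ on $\R^n$. Therefore every $S_k$ is a homothety, and $S_k=S_l$ whenever $k\sim l$. By irreducibility they all equal one map $T$. Definition \ref{def-sol} now gives $v_k\circ T=u_k+\mathrm{const}$. Comparing the densities, we see that $T\in\mathcal S$.

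\medskip

\textbf{Proof of (iii).} For small $\eta$, the densities $\nu_k^\eta=(1+\eta\phi_k)\mu_k$ satisfy \eqref{adm} uniformly, and
$$F(\nu^\eta)-F(\mu)=\frac{\eta^2}2F''(\phi)+O(|\eta|^3).$$
Hence $F''\geq0$ by (i). Suppose that $F''(\phi)=0$. Then $\phi$ minimizes $F''$, so it solves \eqref{lin}. Moreover, \eqref{key-est} with $\log N$ comparable to $|\eta|^{-3}$ gives
$$\big|L_\omega^{kl}(\nu^\eta)-L_\omega^{kl}(\mu)\big|^2\leq C|\eta|^3\log\frac1{|\eta|}.$$
So the derivative of $L_\omega^{kl}(\nu^\eta)$ vanishes at $\eta=0$.

Fix $k\sim l$ and finitely many smooth $\omega_j$. Let $\mathbf w=(\omega_j*\mu_l)_j$ and $\dot{\mathbf w}=(\omega_j*(\phi_l\mu_l))_j$. We have just proved the identity
\begin{equation}\label{first}
\int\big(A(\mathbf w)\phi_k+\n A(\mathbf w)\cdot\dot{\mathbf w}\big)\mu_k\,dx=0
\end{equation}
for $A(\mathbf w)=\exp(-t\cdot\mathbf w)$ with $t$ small. Differentiating in $t$ we obtain it for polynomials. Since $\mathbf w$ and $\dot{\mathbf w}$ are bounded, it holds for every $A\in C^1$.

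Write $R=R^{\mu_l}$ and define the continuous vector field
$$X_l=(DR)^{-1}\Big(\frac z{|z|}*(\phi_l\mu_l)\Big)\quad\mbox{on }\R^n\setminus\{0\}.$$
Let $\psi\in C_c^1(\R^n\setminus\{0\})$. We apply \eqref{first} to $\mathbf w=(R,\omega*\mu_l)$, first with $A(r,w)=\psi(R^{-1}r)$ and then with $A(r,w)=\psi(R^{-1}r)\big(w-\omega*\mu_l(R^{-1}r)\big)$. We obtain
\begin{align}
\phi_k\mu_k&=\dv(X_l\mu_k)&&\mbox{in }\mathcal D'(\R^n\setminus\{0\}),\label{div}\\
\omega*(\phi_l\mu_l)&=X_l\cdot\n(\omega*\mu_l)&&\mbox{in }\Omega_k\setminus\{0\}.\label{graphs}
\end{align}

Let $m_\xi(t)$ and $\dot m_\xi(t)$ be the integrals of $\mu_l$ and of $\phi_l\mu_l$ over $\{z\cdot\xi<t\}$. In \eqref{graphs} we take $\omega(z)=\int_{\{\xi\cdot z>0\}}\zeta(\xi)\,d\xi$ with $\zeta\in C^\infty(S^{n-1})$, so that $\omega*\mu_l(x)=\int\zeta(\xi)m_\xi(x\cdot\xi)\,d\xi$. Since $\zeta$ is arbitrary,
$$\dot m_\xi(x\cdot\xi)=m_\xi'(x\cdot\xi)\,X_l(x)\cdot\xi\quad\mbox{for a.e. }(x,\xi)\in\Omega_k\times S^{n-1}.$$
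We have $m_\xi'>0$ a.e. on $(-r_0,r_0)$. By Lemma \ref{geom}, $X_l$ agrees on $\Omega_k\setminus\{0\}$ with a field $Y(x)=cx+b$.

By \eqref{div}, $\log\mu_k$ has bounded derivative along the flow lines of $Y$ in a punctured neighbourhood of the origin. So either $b=0$, or $\mu_k$ is bounded near the origin. In both cases $\int_{B_r(0)}|Y|\mu_k=o(r)$, and therefore
\begin{equation}\label{div2}
\phi_k\mu_k=\dv(Y\mu_k)\quad\mbox{in }\mathcal D'(\R^n).
\end{equation}
For the kernels $\kappa(z)=z/|z|$ and $\kappa(z)=\log|z|$, an integration by parts gives
\begin{equation}\label{comm}
\kappa*\dv(Y\mu_k)=Y\cdot\n(\kappa*\mu_k)-c\,(z\cdot\n\kappa)*\mu_k.
\end{equation}
The last term is zero for the first kernel and constant for the second.

The first kernel shows that $X_k=Y$ on $\R^n\setminus\{0\}$. Thus every $X_k$ has the form $cx+b$, and $X_k=X_l$ whenever $k\sim l$. By irreducibility, \eqref{div2} holds with one field $Y$ for all $k$. Now \eqref{lin} and \eqref{comm}, with the second kernel, give $\phi_k=Y\cdot\n u_k+\mathrm{const}$. Inserting this in \eqref{div2}, we find that $Y\cdot\n h_k$ is a constant multiple of $h_k$ in the sense of distributions. Hence the flow of $Y$ lies in $\mathcal S$.
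\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
If $e^{-V_k}$ is integrable, then $h_k\,dx$ is a finite measure which every $T\in\mathcal S$ must preserve. So $\mathcal S$ is trivial. Since $u(-x)$ is a solution whenever $u$ is, Corollary \ref{cor1} follows.

In Corollary \ref{cor2}, $\mathcal S$ is the group of dilations if some $\alpha_k>0$, and the group of all homotheties otherwise. Only the radial symmetry remains to be proved. If all $\alpha_k=0$, we first translate the solution so that $R^{\mu_1}(0)=0$. For an orthogonal map $O$, Theorem \ref{thm} gives $O_\#\mu=T_\#\mu$ with $T\in\mathcal S$. We have $T(0)=0$, either because $T$ is a dilation or because $R^{\mu_1}$ and $R^{O_\#\mu_1}$ both vanish only at the origin. The function $|x|$ has the same law under $\mu_1$ and $O_\#\mu_1$, so $T$ is the identity.
\end{proof}

\end{document}
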